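# Sharp decay rates and large deviations for the number of excitations in a Bose gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the ground state of $N$ interacting bosons, the probability of finding $\ell$ particles outside the condensate is known to decay exponentially at some small rate. We prove matching upper and lower bounds for all $\ell\le\delta N$, with a rate function given by a Hamilton–Jacobi equation. This covers the trapped mean-field gas, including Coulomb interactions, and the Gross–Pitaevskii regime on the torus. On the torus, for the Gross–Pitaevskii gas and for mean-field interactions of positive type, we also determine exactly which exponential moments stay bounded.

## 1. Introduction

### 1.1 Setting

Let $\Psi_N$ be the normalized bosonic ground state in one of two regimes. In both, $\varphi$ is the condensate, $Q=1-|\varphi\rangle\langle\varphi|$ and $\mathfrak h=\operatorname{Ran}Q$.

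**(MF)** The Hamiltonian is
$$H_N=\sum_j\big(-\Delta_j+V^{\rm ext}(x_j)\big)+\frac1{N-1}\sum_{i<j}v(x_i-x_j).$$
The space is $\mathbb R^3$, with $V^{\rm ext}$ locally bounded and tending to $+\infty$, or the unit torus $\mathbb T^3$, with $V^{\rm ext}=0$. The potential $v$ is real, even and non-constant, and $v^2\le C(1-\Delta)$. We assume that the Hartree functional has a unique minimizer $\varphi>0$ (up to phase), with energy $e_{\rm H}$. Put $h=-\Delta+V^{\rm ext}+v*\varphi^2-\mu_{\rm H}$, where $h\varphi=0$, and
$$W(x,y)=v(x-y)-v*\varphi^2(x)-v*\varphi^2(y)+\langle\varphi^2,v*\varphi^2\rangle .$$
Let $K$ be the operator on $\mathfrak h$ with kernel $\varphi(x)W(x,y)\varphi(y)$. It is nonzero because $v$ is non-constant. We assume $h+2K>0$ on $\mathfrak h$. Uniqueness and this non-degeneracy are automatic if $\hat v\ge0$, so both cases of [MP] are included.

**(GP)** The Hamiltonian is $H_N=-\sum_j\Delta_j+\sum_{i<j}N^2V(N(x_i-x_j))$ on $\mathbb T^3$. Here $V\in L^3(\mathbb R^3)$ is nonnegative, radial and compactly supported, with scattering length $\mathfrak a>0$. We put $g=8\pi\mathfrak a$, $\varphi=1$, $h=-\Delta$ and $K=g$.

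We call the system *of positive type* in case (GP), and in case (MF) if $\hat v\ge 0$. Define
$$\mathcal N=\sum_jQ_j,\qquad P_N(\ell)=\|1(\mathcal N=\ell)\Psi_N\|^2,\qquad \mathbb P_N(\mathcal N\ge\ell)=\sum_{k\ge\ell}P_N(k).$$

The Bogoliubov ground state is proportional to $\Phi_T=\exp(\frac12\iint T(x,y)a_x^*a_y^*)\Omega$. The operator $T$ on $\mathfrak h$ is real, symmetric and Hilbert–Schmidt, with $\|T\|<1$, and it solves
$$hT+Th+(1+T)K(1+T)=0 \tag{1}$$
(see Section 2.1). Hence $T\ne0$, and $T\le0$ if $K\ge0$. Set
$$\alpha=\|T\|,\qquad \kappa_*=\log(1/\alpha).$$
For systems of positive type on the torus, $T$ is a Fourier multiplier $t_p$, and (1) gives
$$\cosh\kappa_*=1+\min_{p\in2\pi\mathbb Z^3\setminus0}\frac{p^2}{\hat v(p)}\quad\text{(MF)},\qquad \cosh\kappa_*=1+\frac{\pi}{2\mathfrak a}\quad\text{(GP)}. \tag{2}$$

### 1.2 Previous results

- Mitrouskas and Pickl [MP] proved $P_N(\ell)\le Ce^{-\varepsilon\ell}$ for some $\varepsilon>0$ in (MF), for bounded $v$ with $\hat v\ge0$ and for the repulsive Coulomb potential.
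- Nam and Rademacher [NR] proved $\langle e^{\kappa\mathcal N}\rangle\le C$ for some small $\kappa>0$ in (GP). Behrmann, Brennecke and Rademacher [BBR] extended this to traps.
- Rademacher [R] computed $\lim_N\langle e^{\kappa\mathcal N}\rangle$ in (GP) for small $\kappa$. She deduced an upper tail bound and left a matching lower bound open.
- Coudreuse, Rademacher and Tse [CRT] identified the limit law of $\mathcal N$ in (GP) and its tail rate. There $N\to\infty$ is taken before $\ell\to\infty$.

To my knowledge, no sharp bound was known when $\ell$ grows proportionally to $N$, or throughout the range $1\ll\ell\ll N$. The optimal exponent was also unknown.

### 1.3 New results

Write $(f,f')=\int ff'$ for the bilinear pairing, and $\mathfrak h_n=\otimes_{\rm sym}^n\mathfrak h$. We use power series on $\mathfrak h$,
$$F(z)=\sum_n(F_n,z^{\otimes n}),\qquad F_n\in\mathfrak h_n,\qquad \|F\|_r=\sum_nr^n\|F_n\|.$$
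Let $\partial F$ be the gradient. Then $d\Gamma(A)F=(z,A\partial F)$, and $\mathcal N$ multiplies $F_n$ by $n$. Put
$$\mathbb K=d\Gamma(h),\qquad\omega_S=(1-\mathcal NS)\varphi+\partial S.$$
The Hamilton–Jacobi equation is
$$\mathcal E(S):=\mathbb KS+\tfrac12\big((\varphi+z)^{\otimes2},\,w\ \omega_S\otimes\omega_S\big)=\text{const}, \tag{3}$$
with $w=W$ in (MF) and $w=g\,\delta(x_1-x_2)$ in (GP). It is read degree by degree, and in (GP) as an identity of distributions.

Starting from $S_2(z)=\frac12(z,Tz)$, equation (3) recursively determines a series $S=S_2+S_3+\cdots$. We shall prove that it converges near $0$. For a small fixed $\rho_0$, define
$$M(\rho)=\max_{\|z\|\le\rho}\operatorname{Re}S(z),$$
$$I(x)=-x\log x-(1-x)\log(1-x)+2\sup_{0<\rho\le\rho_0}\big(x\log\rho-M(\rho)\big).$$

**Theorem 1 (matching bounds).** In (MF) and (GP) there are $\delta,c,C>0$ such that, for all large $N$ and all $1\le\ell\le\delta N$,
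$$c\,\ell^{-1/2}e^{-NI(\ell/N)-\epsilon_N\ell}\le P_N(\ell)+P_N(\ell+1)\le\mathbb P_N(\mathcal N\ge\ell)\le C\ell^{C}e^{-NI(\ell/N)+\epsilon_N\ell}.$$
Here $\epsilon_N=0$ in (MF), and $\epsilon_N\to0$ in (GP). As $x\to0$,
$$I(x)=\kappa_*x-2\beta\,(x/\alpha)^{3/2}+O(x^2), \tag{4}$$
where $\beta=\max_{\mathbb S}\operatorname{Re}S_3$ and $\mathbb S=\{u:\|u\|=1,\ (u,Tu)=\alpha\}$. For systems of positive type, $\beta=0$.

Two consecutive values of $\ell$ are needed because $\Phi_T$ has only even components. In particular, Theorem 1 gives
$$\frac1\ell\log\mathbb P_N(\mathcal N\ge\ell)\to-\kappa_*\quad(1\ll\ell\ll N),$$
$$\frac1N\log\mathbb P_N(\mathcal N\ge xN)\to-I(x)\quad(0<x<\delta).$$

The second theorem controls the whole range $\ell\le N$.

**Theorem 2 (optimal exponent).** Let the system be of positive type, and define $\kappa_0>0$ by
$$\cosh\kappa_0=1+\|h^{-1/2}Kh^{-1/2}\|^{-1}.$$
Then $\langle\Psi_N,e^{\kappa\mathcal N}\Psi_N\rangle$ stays bounded for every $\kappa<\kappa_0$, and tends to infinity for every $\kappa\ge\kappa_*$. On the torus, in both regimes, $\kappa_0=\kappa_*$ is given by (2), and
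$$\lim_{N\to\infty}\langle\Psi_N,e^{\kappa\mathcal N}\Psi_N\rangle=\prod_{p\ne0}\Big(\frac{1-t_p^2}{1-e^{2\kappa}t_p^2}\Big)^{1/2}\qquad\text{for all }\kappa<\kappa_* .$$

Thus the main theorem of [MP] holds for every $\varepsilon<\kappa_0$ and fails for every $\varepsilon>\kappa_*$. The exact threshold for the ground state in the theorem of [NR] is $\operatorname{arcosh}(1+\pi/(2\mathfrak a))$.

We do not determine the rate for $x>\delta$, or the exact moment threshold in a trap when $\kappa_0<\kappa_*$. The trapped Gross–Pitaevskii regime is not treated.

The main step is to write the ground state as $e^{NS^N}$, with $S^N\to S$, up to an error $e^{-cN}$. The exponential ansatz is that of coupled-cluster theory (Coester–Kümmel) and of the complex WKB method. Lemma 4 uses a Birman–Schwinger operator and a decomposition of Faddeev type. Theorem 2 combines Theorem 1 with an Agmon weight, as in [NR], and with the de Finetti method of [LNR].

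## 2. Preliminaries

### 2.1 Results used from the literature

The unitary excitation map $U_N\Psi=(\chi^{(n)})_{n\le N}$ of [LNSS] is characterized by
$$\big(\Psi,(\varphi+z)^{\otimes N}\big)=\sum_n\binom Nn^{1/2}(\chi^{(n)},z^{\otimes n}). \tag{5}$$

**(B) Bogoliubov theory.** *For large $N$, the ground state of $H_N$ is simple, with a spectral gap bounded below uniformly in $N$. Up to phases, $U_N\Psi_N\to\Phi_T/\|\Phi_T\|$ in Fock space.*

In (MF) this is [LNSS, Theorem 2.2 and Appendix A]; its condensation hypothesis follows from [LNR]. The limit is the unique ground state of $d\Gamma(h+K)+\frac12\iint K(a^*a^*+aa)$. It is a real pure quasi-free state, hence proportional to some $\Phi_T$. The zero- and two-particle components of its eigenvalue equation give (1). In particular $(h_1+h_2)T\in L^2$, so $hT$ is Hilbert–Schmidt.

In (GP), the gap and the asymptotics $\inf\sigma(H_N)=gN/2+O(1)$ are in [BBCS, Theorem 1.1]. By [BBCS, Section 6] (see also [RS]), $U_N\Psi_N-e^{B(\eta)}e^Ae^{B(\tau)}\Omega\to0$ up to phases. Here:

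- $B(\eta)=\frac12\sum_p\eta_p(b_p^*b_{-p}^*-{\rm h.c.})$, with $b_p^*=a_p^*\sqrt{1-\mathcal N/N}$;
- $|\eta_p|+|\tau_p|\le Cp^{-2}$ and $\eta_p+\tau_p\to\frac14\log\frac{p^2}{p^2+2g}$;
- $A$ is $N^{-1/2}$ times a cubic generator, and tends to zero on vectors with finitely many particles and modes.

Along subsequences the generators converge on this core, so the unitaries converge strongly. This gives (B) with $t_p=\tanh(\frac14\log\frac{p^2}{p^2+2g})$, which solves (1).

**(dF) Quantum de Finetti theorem** [LNR, Section 2]. *Let $\Xi_N$ be symmetric, with $\|\Xi_N\|\le1$ and $\langle\Xi_N,h_1\Xi_N\rangle\le C$. Along a subsequence, all $k$-particle density matrices converge in trace norm to $\int|u^{\otimes k}\rangle\langle u^{\otimes k}|\,d\mu(u)$, where $\mu$ is a measure on the unit sphere of mass $\lim\|\Xi_N\|^2$.* This form uses that $h$ has compact resolvent.

**(A) Subanalytic functions** [vdDM, Section 4]. *If $G(\rho,u)$ is real-analytic for $\rho$ near $0$ and $u$ in a finite-dimensional sphere, then $\max_uG(\rho,u)$ is $C^1$ on some interval $(0,\rho_0]$.* This is the monotonicity theorem, applied to a subanalytic function.

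### 2.2 The exact equation

Symmetrization is a contraction. Therefore
$$\|FF'\|_r\le\|F\|_r\|F'\|_r,\qquad\|F(y+\cdot)\|_r\le\|F\|_{r+\|y\|}.$$

Put $H=H_N-Ne_{\rm H}$ in (MF) and $H=H_N$ in (GP). Then
$$H=\sum_jh_j+\frac1N\sum_{i<j}w_N(x_i,x_j),$$
with $w_N=\frac N{N-1}W$ in (MF) and $w_N=N^3V(N(x_1-x_2))$ in (GP). Let $E_N=\inf\sigma(H)$.

On the homogeneous polynomial $(\Psi,\psi^{\otimes N})$, the operator $H$ acts as
$$(\psi,h\nabla)+\frac1{2N}(\psi^{\otimes2},w_N\nabla^2).$$
For $\psi=z_0\varphi+z$, write the polynomial as $z_0^NF(z/z_0)$, differentiate, and set $z_0=1$. This represents $H$ as a differential operator $\mathcal L$ on the series $F$ in (5). It changes degrees by at most two, so it also acts on formal series. If $S(0)=0$, the chain rule gives $\mathcal Le^{NS}=N\mathcal E_N(S)e^{NS}$, where
$$\mathcal E_N(S)=\mathbb KS+\tfrac12\Big((\varphi+z)^{\otimes2},\,w_N\big[\omega_S\otimes\omega_S+\tfrac1NB_S+\tfrac1N\partial^2S\big]\Big), \tag{6}$$
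$$B_S=(\mathcal N(\mathcal N+1)S-1)\,\varphi\otimes\varphi-\varphi\otimes\partial\mathcal NS-\partial\mathcal NS\otimes\varphi .$$

## 3. Solving the equation up to a degree proportional to $N$

**Proposition 3.** For small $r>0$, the solution $S$ of (3) has real kernels and $\|S\|_r<\infty$. Let $n_0=\lfloor r^5N\rfloor$. For large $N$ there is a polynomial $S^N$, with $S^N(0)=0$ and kernels in the domain of $\mathbb K$, such that $\mathcal E_N(S^N)$ has no terms of degrees $1,\dots,n_0-2$. Moreover:

- in (MF), $\|S^N-S\|_r\le C/N$;
- in (GP), $S^N_1=0$ and $\|S^N-S\|_r\to0$.

### 3.1 The common scheme

In each regime we choose a norm $|\cdot|_r\ge c\|\cdot\|_r$ on series without constant term. We define two maps $\Theta,\Theta_N$ on the ball $|U|_r\le r^{5/2}$, with $\Theta_N$ acting on polynomials of degree at most $n_0$. Their fixed points $U$ give the required solutions $S_2+U$. We verify the following for $N\ge N(r)$, with $C$ independent of $r$.

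1. Both maps have Lipschitz constant at most $Cr^{1/2}$.
2. $|\Theta(0)|_r\le Cr^3$, and $\Theta$ preserves real series of order at least $3$.
3. If $U'$ is the fixed point of $\Theta$ truncated at degree $n_0$, then $|\Theta_N(U')-U'|_r$ is $O(1/N)$ in (MF) and $o(1)$ in (GP).

By 1 and 2, $\Theta$ has a unique fixed point $U$, with $|U|_r\le Cr^3$. The same holds with $2r$, and uniqueness shows that the fixed points agree. Hence
$$|\mathcal NU|_r<\infty,\qquad |U-U'|_r\le C2^{-n_0}. \tag{7}$$
By 1 and 3, the contraction principle applies to $\Theta_N$ in a small ball around $U'$. This gives the proposition.

### 3.2 The mean-field regime

Let $D=h+K+TK$ and $\mathbb D=d\Gamma(D)$. Since $hT$ is bounded, $1-T^2$ maps the domain of $h$ onto itself. On that domain, (1) gives
$$D(1-T^2)=\tfrac12(1+T)(h+2K)(1+T)+\tfrac12(1-T)h(1-T)\ge c>0.$$
Thus $D$ is symmetric and strictly positive for the equivalent inner product
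$$\langle f,f'\rangle_*=\langle f,(1-T^2)^{-1}f'\rangle .$$
It is self-adjoint there, being a bounded perturbation of $h$. Also $\langle f,Df\rangle_*=\langle f,hf\rangle+O(\|f\|^2)$.

Give $\mathfrak h_n$ the tensor norm $\|\cdot\|_*\ge\|\cdot\|$. Let $\|\cdot\|_{*,r}$ be the resulting algebra norm, and put $|S|_r=\|\mathbb DS\|_{*,r}$. Changing between the two norms in at most two variables costs only a constant. Symmetry gives $\langle S_n,D_1S_n\rangle_*=n^{-1}\langle S_n,\mathbb DS_n\rangle_*$, and $\mathbb D\ge cn$ on $\mathfrak h_n$. So
$$\|(1+h_1)^{1/2}S_n\|_*\le Cn^{-1}\|\mathbb DS_n\|_* . \tag{8}$$

Write $\mathcal B[A]=((\varphi+z)^{\otimes2},WA)$. We have $W^2\le C(1+h_1)$ and $\int\varphi(x)^2W(x,y)dx=0$. The kernels of $\partial S_n$ and $\partial^2S_n$ are $nS_n$ and $n(n-1)S_n$. Summing (8) over degrees therefore gives, in the norm $\|\cdot\|_{*,r}$,
$$\begin{aligned}
&\mathcal NS=O(|S|_r),\qquad \mathcal B[\partial^2S]=O(r^{-2}|\mathcal NS|_r),\\
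&\mathcal B[\varphi\otimes\varphi]=(z,Kz),\qquad \mathcal B[\varphi\otimes\partial S]=d\Gamma(K)S+O(r|S|_r),\\
&\mathcal B[\partial S\otimes\partial S']=(\partial S,K\partial S')+O(r^{-1}|S|_r|S'|_r),\\
&(\partial S,K\partial S')=O(r^{-2}|S|_r|S'|_r).
\end{aligned}\tag{9}$$
The two remainders are linear and bilinear, respectively, and have higher degree than the corresponding main terms.

With $m=1-\mathcal NS$,
$$\mathcal E(S)=\mathbb KS+\tfrac12m^2(z,Kz)+m\,\mathcal B[\varphi\otimes\partial S]+\tfrac12\mathcal B[\partial S\otimes\partial S].$$
The degree-preserving part of its linearization at $S_2$ is $\mathbb K+d\Gamma(K)+(Tz,K\partial)=\mathbb D$. Write
$$\mathcal E(S_2+U)=\mathbb DU+\Phi(U).$$
Since $|S_2|_r=O(r^2)$, (9) shows that $\Phi$ has Lipschitz constant $O(r^{1/2})$ on the ball. The largest contribution comes from $\mathcal B[\partial U\otimes\partial U]$; all others are $O(r)$. By (1), $\Phi(0)$ is a fixed polynomial of order at least $3$, and $\Phi$ preserves order at least $3$.

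Define $\Theta(U)=U-\mathbb D^{-1}\mathcal E(S_2+U)$, discarding the constant term. Define $\Theta_N$ in the same way from the terms of $\mathcal E_N$ of degrees $1,\dots,n_0$. We have
$$\mathcal E_N(S)-\mathcal E(S)=\tfrac1{2(N-1)}\mathcal B[\omega_S\otimes\omega_S+B_S+\partial^2S].$$
On polynomials of degree at most $n_0$, this difference has Lipschitz constant $O(r^{-2}n_0/N)=O(r^3)$. At $S_2+U'$ it is $O(1/N)$, by (7). This proves 1–3.

### 3.3 The Gross–Pitaevskii regime

Let $f$ be the zero-energy scattering solution. Let $\mathcal M^\circ$ be the bounded nonnegative operator on $L^2(V\,dy)$ with kernel $(8\pi|y-y'|)^{-1}$. Then
$$(1+\mathcal M^\circ)f=1,\qquad 0\le f\le1,\qquad \int Vf=g.$$
Put $g_N(p)=\int V(y)f(y)e^{ip\cdot y/N}dy$. Then $|g_N|\le g$ and $|g_N(p)-g|\le C|p|/N$.

We write $P=p_1+p_2$, $k=(p_1-p_2)/2$ and $\langle p\rangle^2=1+p^2$. For functions of $n\ge2$ variables, define
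$$(\gamma_N\psi)(y,X;\cdot)=\psi\big(X+\tfrac y{2N},X-\tfrac y{2N},\cdot\big),\qquad(\operatorname{tr}\psi)(X;\cdot)=\psi(X,X,\cdot).$$
The variable $y$ carries the measure $V\,dy$, so $\gamma_N^*\gamma_N=w_N$. Cauchy–Schwarz in momentum space gives the standard trace bound
$$\|\gamma_N\psi\|+\|\operatorname{tr}\psi\|\le C\|\langle p_1\rangle\langle p_2\rangle\psi\|. \tag{10}$$
If $\hat\psi=0$ for $|p_1|,|p_2|\le R$, the constant improves to $CR^{-1/4}$. For $\psi\in\mathfrak h_n$, symmetry bounds the right side of (10) by $Cn^{-1}\|\mathbb K\psi\|$.

Poisson summation of the Yukawa potential gives, for $\mu\ge1$ and $|x|\le\frac12$,
$$\sum_{k\in2\pi\mathbb Z^3+P/2}\frac{e^{ik\cdot x}}{2(k^2+\mu^2)}=\frac1{8\pi|x|}+O(\mu), \tag{11}$$
uniformly in $P$. The series converges in $L^2$.

Define maps $\iota_j:\mathfrak h_{n-j}\to L^2(\mathbb T^6)\otimes\mathfrak h_{n-2}$ by
$$\iota_0u=u,\qquad\iota_1u=u(x_1,x_3,\dots)+u(x_2,x_3,\dots),\qquad\iota_2u=u(x_3,\dots).$$
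They satisfy $(1+z)^{\otimes2}\otimes z^{\otimes(n-2)}=\sum_j\iota_jz^{\otimes(n-j)}$. For $n-j\ge2$, put $J_j=\gamma_N\iota_j\mathbb K^{-1}$. By (10) and $\mathbb K\ge\mathcal N$,
$$\|J_j\|\le C/n,\qquad\|\gamma_NJ_1^*\|+\|\gamma_NJ_2^*\|\le C/n. \tag{12}$$
Here we used that $\gamma_N\iota_1$ and $\gamma_N\iota_2$ are uniformly bounded. The operator
$$\mathcal M_n=\frac1N\binom n2\gamma_N\mathbb K^{-1}\iota_0^*\gamma_N^*$$
is nonnegative, and it is bounded for fixed $N$ by Sobolev's inequality. Thus $\|(1+\mathcal M_n)^{-1}\|\le1$.

The next lemma produces the scattering length, uniformly in $n$.

**Lemma 4.** For $\phi\in L^2(\mathbb T^3)\otimes\mathfrak h_{n-2}$, put $\tau=1+n^{-1}\sum_{l\ge3}p_l^2$ and $[\phi]^2=\langle\phi,(P^2+\tau)\tau\phi\rangle$. Then
$$\|(1+\mathcal M_n)^{-1}(1\otimes\phi)-f\otimes\phi\|\le C\frac nN[\phi].$$

*Proof.* It suffices to prove this bound for $\mathcal M_n(f\otimes\phi)-(1-f)\otimes\phi$. The function $Y=\gamma_N^*(f\otimes\phi)$ has Fourier coefficients $g_N(k)\hat\phi(P;p_3,\dots)$. Let $Y^{ij}$ denote $Y$ with variables $i,j$ in the first two slots. Then $\mathcal M_n(f\otimes\phi)$ has coefficients
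$$\frac1N\sum_{\substack{p_1+p_2=P\\p_1,p_2\ne0}}\frac{e^{ik\cdot y/N}}{\sum_lp_l^2}\sum_{i<j}\hat Y^{ij}\qquad(p_3,\dots,p_n\ne0).$$

*The pair $\{1,2\}$.* Replace the denominator by $2+\sum_lp_l^2=:2(k^2+\mu^2)$, and restore the omitted terms. This changes the multiplier of $\hat\phi$ by $O(1/N)$. By (11), the multiplier is
$$\mathcal M^\circ f(y)+O(\mu/N)=1-f(y)+O(\mu/N).$$
Finally, $\|\mu\phi\|\le C\sqrt n\,[\phi]$.

*The $2(n-2)$ pairs meeting $\{1,2\}$ once.* The term $\{1,3\}$ is bounded pointwise by
$$\frac CN\langle p_3\rangle^{-2}\sum_{p'+p_2=P+p_3}|\hat\phi(p';p_2,p_4,\dots)|.$$
By (10) and $\sum\langle p\rangle^{-4}<\infty$, its norm is at most $CN^{-1}\|\langle P\rangle\langle p_3\rangle\phi\|$. By symmetry this is at most $CN^{-1}[\phi]$.

*The pairs disjoint from $\{1,2\}$.* Put
$$\phi_P(P';p_5,\dots)=\sum_{p_1+p_2=P}|\hat\phi(P';p_1,p_2,p_5,\dots)|.$$
Drop $p_1^2+p_2^2$ from the denominator. The sum of these terms is then bounded pointwise by $\frac CN\binom{n-2}2(\operatorname{tr}\mathbb K^{-1})^*\phi_P$, where $\operatorname{tr}\mathbb K^{-1}$ acts on $\mathfrak h_{n-2}$ and has norm at most $C/n$. By (10), $\sum_P\|\phi_P\|^2\le C\|\langle p_3\rangle\langle p_4\rangle\phi\|^2\le C[\phi]^2$.

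Adding the three bounds proves the lemma. ∎

**Norms.** For the rest of this subsection all series are translation invariant. In particular, scalar series have no linear term. Put $|S|_r=\|\mathcal NS\|_r$.

We also use series $A$ depending continuously on two points $x_1,x_2$. Let $A_n$ be the kernel of degree $n-2$ in $z$, and set
$$\|A\|_{\infty,r}=\sum_nr^n\sup_{x_1,x_2}\|A_n(x_1,x_2;\cdot)\|.$$
By translation invariance, $x\mapsto S_n(x,\cdot)$ is continuous with constant norm $\|S_n\|$. Hence
$$\|1\otimes\partial S\|_{\infty,r}\le r|S|_r,\quad\|\partial S\otimes\partial S'\|_{\infty,r}\le|S|_r|S'|_r,\quad\|FA\|_{\infty,r}\le\|F\|_r\|A\|_{\infty,r}. \tag{13}$$

**The linear problem.** Given $A$, consider the system
$$s_n=-\tfrac12\sum_{j=0}^2J_j^*\xi_{n+j},\qquad\xi_n=\gamma_N\Big(A_n+\frac{n(n-1)}Ns_n\Big),\qquad2\le n\le n_0+2, \tag{14}$$
with $\xi_n=0$ for $n>n_0+2$. Eliminating $s_n$ gives
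$$(1+\mathcal M_n)\xi_n=\gamma_NA_n-\frac1N\binom n2\gamma_N(J_1^*\xi_{n+1}+J_2^*\xi_{n+2}).$$
This has a unique solution, by downward recursion. By (12), the last term has norm at most $C\frac nN(\|\xi_{n+1}\|+\|\xi_{n+2}\|)$. Since $n/N\le2r^5$,
$$\sum_nr^n\|\xi_n-(1+\mathcal M_n)^{-1}\gamma_NA_n\|\le Cr^3\|A\|_{\infty,r}, \tag{15}$$
where the sum is over $n\le n_0+2$. Define $\mathcal G_NA=\sum_{n\le n_0}s_n$.

Let $j\in\{1,2\}$, $u\in\mathfrak h_{n-j}$ and $\phi=\operatorname{tr}\iota_j\mathbb K^{-1}u$. Symmetry gives $[\phi]\le C\|u\|/n$, and $\|J_ju-1\otimes\phi\|\le C\|u\|/N$. Lemma 4 and duality therefore yield
$$J_j^*(1+\mathcal M_n)^{-1}\gamma_NA_n=\mathbb K^{-1}\iota_j^*\operatorname{tr}^*\bar A_n+O(N^{-1}\|\gamma_NA_n\|),\qquad\bar A:=\int Vf\,\gamma_NA\,dy.$$
Combining this with (12) and (15), we get, in the norm $|\cdot|_r$ and in degrees $2,\dots,n_0$,
$$\mathcal G_NA=-\tfrac12\sum_{j=1,2}\mathbb K^{-1}\iota_j^*\operatorname{tr}^*\bar A+O(\|A\|_{\infty,r}). \tag{16}$$
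The $j$-th term is $O(r^{-j}\|A\|_{\infty,r})$.

The limiting operator is
$$\mathcal GA=-\frac g2\sum_{j=0}^2\mathbb K^{-1}\iota_j^*\operatorname{tr}^*\operatorname{tr}A,$$
restricted to degrees at least $2$. It satisfies (16) with $g\operatorname{tr}A$ in place of $\bar A$. Moreover,
$$|\mathcal G_NA-\mathcal GA|_r\to0\qquad\text{whenever }\|A\|_{\infty,r}<\infty. \tag{17}$$
By uniform boundedness and density, it suffices to check this for a trigonometric polynomial $A=A_n$. Lemma 4 then gives $\xi_n\to f\otimes\operatorname{tr}A_n$, and all other $\xi_m$ are $O(1/N)$. Dominated convergence, with $g_N\to g$, gives (17).

**The nonlinear problem.** Let $D=p^2+g(1+t_p)\ge p^2$ and $\mathbb D=d\Gamma(D)$, so that $\|\mathbb D^{-1}\mathbb K\|\le1$. With $S=S_2+U$, define
$$\Theta(U)=U-\mathbb D^{-1}\mathbb K\big(S-\mathcal G[\omega_S^{\otimes2}]\big),$$
$$\Theta_N(U)=U-\mathbb D^{-1}\mathbb K\big(S-\mathcal G_N[\omega_S^{\otimes2}+N^{-1}B_S]\big).$$
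A fixed point of $\Theta$ solves (3). At a fixed point of $\Theta_N$, (14) says that (6) vanishes in degrees $2,\dots,n_0-2$. Degree $1$ vanishes by translation invariance. The kernels lie in $H^1$ by (14), and then in $H^2$ because $V\in L^3$.

Let $u=U-\tilde U$ be the difference of two points of the ball. By (13),
$$\omega_S^{\otimes2}-\omega_{\tilde S}^{\otimes2}=A'+A''+O(r^{5/2}|u|_r),$$
where
$$A'=1\otimes\partial u+\partial u\otimes1=O(r|u|_r),$$
$$A''=Tz\otimes\partial u+\partial u\otimes Tz-2\mathcal Nu=O(r^2|u|_r).$$
For polynomials of degree at most $n_0$, the difference of the terms $N^{-1}B_S$ is $O(r^6|u|_r)$.

Insert this in (16). All contributions are $O(r^{1/2}|u|_r)$, except possibly the following three:
$$\iota_1^*\operatorname{tr}^*\bar A'=4\,d\Gamma(g_N(p/2))u,\qquad\iota_2^*\operatorname{tr}^*\bar A'=0,\qquad\iota_2^*\operatorname{tr}^*\bar A''=2\,d\Gamma(g_N(p)t_p-g)u.$$
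After applying $\mathbb K^{-1}$, replacing $g_N$ by $g$ costs $O(|u|_r/N)$. The difference of the $\mathcal G_N$ terms is therefore
$$-\mathbb K^{-1}d\Gamma(g(1+T))u+O(r^{1/2}|u|_r)=u-\mathbb K^{-1}\mathbb Du+O(r^{1/2}|u|_r).$$
The same holds for $\mathcal G$. This proves 1.

Statement 2 follows from (1), which is the degree-two part of (3). Statement 3 follows from (7), (16) and (17). Proposition 3 is proved. ∎

## 4. The Taylor coefficients of $e^{NS^N}$

### 4.1 The rate function

The series $S$ is weakly continuous on small balls. So $M(\rho)$ is attained at some $z_\rho$, and we may take $\|z_\rho\|=\rho$ by the maximum principle.

**Lemma 5.** For small $\rho_0$, the function $M$ is $C^1$ on $(0,\rho_0]$ and convex in $\log\rho$. Moreover,
$$M(\rho)=\tfrac\alpha2\rho^2+\beta\rho^3+O(\rho^4),\qquad\rho M'(\rho)=(\mathcal NS)(z_\rho)=\alpha\rho^2+O(\rho^3).$$

*Proof.* Convexity follows from the three-circles theorem on complex lines.

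Regard $\mathfrak h$ as a real Hilbert space. The compact quadratic form $\operatorname{Re}(z,Tz)$ has top eigenvalue $\alpha$, with a finite-dimensional eigenspace $E$ whose unit sphere is $\mathbb S$. The function $\sigma(\rho,z)=\rho^{-2}\operatorname{Re}S(\rho z)$ is real-analytic, also at $\rho=0$. As $\rho\to0$, its maximizers on the unit sphere approach $\mathbb S$.

Near $\mathbb S$, write $z=\sqrt{1-\|y\|^2}\,u+y$ with $u\in\mathbb S$ and $y\perp E$. At $\rho=0$, the function $\sigma$ equals $\alpha/2$ minus a coercive quadratic form in $y$. The analytic implicit function theorem gives a unique small maximizer $y(\rho,u)=O(\rho)$. Thus $\rho^{-2}M(\rho)=\max_{\mathbb S}G(\rho,\cdot)$, where $G$ is analytic and
$$G(\rho,u)=\alpha/2+\rho\operatorname{Re}S_3(u)+O(\rho^2).$$
This proves the expansion, and (A) gives differentiability.

The nonnegative function $\zeta\mapsto M(|\zeta|\rho)-\operatorname{Re}S(\zeta z_\rho)$ vanishes at $\zeta=1$. Its gradient in $\zeta\in\mathbb C$ therefore vanishes there, which gives $\rho M'(\rho)=(\mathcal NS)(z_\rho)$. Finally, $\mathcal NS=2S+O(\rho^3)$ on the ball of radius $\rho$. ∎

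For small $x$, the supremum defining $I(x)$ is attained at a point $\rho_x$ with $\rho_xM'(\rho_x)=x$. It satisfies $\rho_x^2=(x/\alpha)(1+O(\sqrt x))$. Substitution gives (4). If $T\le0$, the vectors of $\mathbb S$ are purely imaginary; as $S_3$ has a real kernel, $\beta=0$.

The function $I$ is locally Lipschitz, with $I'(x)=\log((1-x)\rho_x^2/x)$ almost everywhere. Hence, for some $x_0>0$,
$$\kappa_*/2\le I'\le2\kappa_*\qquad\text{a.e. on }(0,x_0]. \tag{18}$$

### 4.2 From supremum norms to Hilbert–Schmidt norms

Fix $\ell$ and write $[F]_s^2=\sum_{n\le\ell}s^{2n}\|F_n\|^2$. Note that $[F]_s\le\|F\|_s$.

**Lemma 6.** Let $F$ be a series on an orthogonal sum $Y\oplus Z$, with $\dim Y=d$ and $\|F\|_{2s}<\infty$. Regard $F(y+\cdot)$ as a series on $Z$. Then
$$[F]_s\le(\ell+1)^{d/2}\sup_{y\in Y,\ \|y\|<s}[F(y+\cdot)]_{\sqrt{s^2-\|y\|^2}}.$$

*Proof.* Let $F_{jk}$ be the kernel of the part of bidegree $(j,k)$. Then $\|F_n\|^2=\sum_{j+k=n}\binom nk^{-1}\|F_{jk}\|^2$.

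Average the square of the quantity in the supremum over $y=s\sqrt t\,e$, with $t$ uniform in $[0,1]$ and $e$ uniform on the unit sphere of $Y$. The result is
$$\sum_j\sum_{k\le\ell}s^{2(j+k)}\frac{j!\,k!}{(j+k+1)!}\binom{j+d-1}{d-1}^{-1}\|F_{jk}\|^2.$$
For $j+k\le\ell$ we have $(j+k+1)\binom{j+d-1}{d-1}\le(\ell+1)^d$. ∎

**Lemma 7.** There is $d$ such that, for all small $\rho$ and all $N,\ell$,
$$\rho^\ell\|(e^{NS})_\ell\|\le(\ell+1)^{(d+1)/2}e^{NM(\rho)}.$$

*Proof.* Put $\tilde S(z)=\rho^{-2}S(\rho z)$ and $\lambda=N\rho^2$. Let $Y$ be spanned by $d$ eigenvectors of $T$, chosen so that $T$ has Hilbert–Schmidt norm at most $\alpha/8$ on $Z=Y^\perp$.

Fix $y\in Y$ with $s^2=1-\|y\|^2>0$. Let $a$ maximize $\operatorname{Re}\tilde S(y+a)-\frac\alpha4\|a\|^2$ over $a\in Z$, $\|a\|\le s$. It exists by weak upper semicontinuity. The first-order condition gives
$$\tilde S(y+a+X)=\tilde S(y+a)+\mu\langle a,X\rangle+\mathcal R(X),\qquad X\in Z.$$
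Here $\mu\ge\alpha/2$, with equality unless $\|a\|=s$, and $\mathcal R$ has order at least $2$. Since $\|\tilde S-S_2\|_4=O(\rho)$, for small $\rho$ we have $\|\mathcal R\|_t\le\alpha t^2/8$ for all $t\le3$.

Choose a complex line $Y'\subset Z$ containing $a$. For $y'\in Y'$ with $\|y'\|<s$, put
$$s'^2=s^2-\|y'\|^2,\qquad b^2=\|y'-a\|^2+s'^2.$$
Then
$$2\operatorname{Re}\langle a,y'-a\rangle=s^2-\|a\|^2-b^2,\qquad\|\mathcal R(y'-a+\cdot)\|_{s'}\le\tfrac\alpha4b^2.$$
The functional $\langle a,\cdot\rangle$ vanishes on $Z\ominus Y'$. On that space, with $t=\|y+a\|$, we therefore obtain
$$\begin{aligned}\lambda^{-1}\log\|e^{\lambda\tilde S(y+y'+\cdot)}\|_{s'}&\le\operatorname{Re}\tilde S(y+a)+\tfrac\mu2(s^2-\|a\|^2-b^2)+\tfrac\alpha4b^2\\&\le\rho^{-2}M(\rho t)+\tfrac\alpha4(1-t^2)\ \le\ \rho^{-2}M(\rho).\end{aligned}$$
The last step uses $M'(\rho')\ge\alpha\rho'/2$ for small $\rho'$. Now apply Lemma 6 to $e^{\lambda\tilde S}$, first with $Y$ and then with $Y'$. ∎

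### 4.3 Two-sided bounds

Let $F=e^{NS^N}$ and $\tilde P(\ell)=\binom N\ell^{-1}\|F_\ell\|^2$.

**Proposition 8.** After decreasing $x_0$, there is $\ell_0$ such that, for large $N$,
$$\tilde P(\ell)\le C\ell^Ce^{-NI(\ell/N)+\epsilon_N\ell}\qquad(1\le\ell\le x_0N),$$
$$\tilde P(\ell)+\tilde P(\ell+1)\ge c\,\ell^{-1/2}e^{-NI(\ell/N)-\epsilon_N\ell}\qquad(\ell_0\le\ell\le x_0N),$$
with $\epsilon_N$ as in Theorem 1.

*Proof.* Put $x=\ell/N$, $\rho=\rho_x$ and $\theta=N\|S^N-S\|_{2\rho}$. Proposition 3 gives $\theta\le C$ in (MF), and $\theta\le C\ell\|S^N-S\|_r$ in (GP). By Stirling's formula,
$$\binom N\ell^{-1}\rho^{-2\ell}e^{2NM(\rho)}\asymp\ell^{1/2}e^{-NI(x)}. \tag{19}$$
Writing $F=e^{NS}e^{N(S^N-S)}$ and using Lemma 7, we get $\rho^\ell\|F_\ell\|\le(\ell+1)^{(d+1)/2}e^{NM(\rho)+\theta}$. This proves the upper bound.

For the lower bound, put $\phi(\zeta)=S^N(\zeta z_\rho)/x$ and write $e^{\ell\phi(\zeta)}=\sum_kc_k\zeta^k$. Then $|c_k|\le\rho^k\|F_k\|$. By Lemma 5,
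$$\phi(\zeta)=\zeta^2/2+O(\rho+\theta/\ell)\qquad(|\zeta|\le2).$$
The error is as small as we wish if $x_0$ is small and $\ell_0,N$ are large. So $\psi=\phi-\log\zeta$ has simple critical points $\zeta_\pm$ near $\pm1$.

Integrate Cauchy's formula over the circle with diameter $[\zeta_-,\zeta_+]$. On it, $\operatorname{Re}\psi$ is $C^2$-close to $\frac12\cos2\vartheta$. It therefore has exactly two local maxima, at $\zeta_\pm$, and they are uniformly non-degenerate. Laplace's method gives
$$c_{\ell+j}=\ell^{-1/2}\sum_\pm e^{\ell\psi(\zeta_\pm)}\big(a_\pm\zeta_\pm^{-j}+O(\ell^{-1/2})\big),\qquad j=0,1,$$
with $|a_\pm|\ge c$. One of the combinations $c_\ell-\zeta_\mp c_{\ell+1}$ cancels the leading term of the smaller saddle. Hence
$$|c_\ell|+|c_{\ell+1}|\ge c\,\ell^{-1/2}\max_\pm e^{\ell\operatorname{Re}\psi(\zeta_\pm)}.$$

If $S^N$ is replaced by $S$, Lemma 5 gives $\zeta_+=1$ and $\ell\operatorname{Re}\psi(1)=NM(\rho)$. The replacement changes $\phi$, and hence the critical value, by $O(\theta/\ell)$. So $\ell\operatorname{Re}\psi(\zeta_+)\ge NM(\rho)-C\theta$. The claim follows from (19) and $\rho^2\binom N{\ell+1}\asymp\binom N\ell$. ∎

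## 5. Proof of Theorem 1

Fix $0<\delta_1<\min(x_0,r^5)$ and let $n_1=\lfloor\delta_1N\rfloor$. Let $\Psi'$ be the $N$-body vector with excitation components $\binom Nn^{-1/2}F_n$ for $n\le n_1+2$, and zero otherwise. Put $\Pi=1(\mathcal N\le n_1)$ and $\tilde\Psi=\Pi\Psi'$. By Proposition 8 and (18),
$$\tilde P(n)\le Ce^{-cn}\qquad(n\le n_1+2). \tag{20}$$

Let $E$ be the constant term of $N\mathcal E_N(S^N)$. Proposition 3 and (6) give $\Pi(H-E)\Psi'=0$. Therefore
$$(H-E)\tilde\Psi=[H,\Pi]\Psi'.$$
The commutator involves only the components $n_1-1,\dots,n_1+2$ of $\Psi'$. It also involves only blocks of $w_N$ containing a condensate projection. Since $\|w_N(1-Q_1)\|\le CN^{3/2}$, (20) yields
$$\|(H-E)\tilde\Psi\|\le e^{-cN}. \tag{21}$$

In each fixed degree, $NS^N(z/\sqrt N)\to S_2(z)$. So the $n$-th component of $U_N\tilde\Psi$ tends to $\sqrt{n!}\,(e^{S_2})_n$, which is the $n$-th component of $\Phi_T$. By (20), $U_N\tilde\Psi\to\Phi_T$ in norm. By (B), $|\langle\Psi_N,\tilde\Psi\rangle|\to\|\Phi_T\|>0$.

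Pairing (21) with $\Psi_N$ now gives $|E-E_N|\le Ce^{-cN}$. The spectral gap then implies
$$\|\Psi_N-c_N\tilde\Psi\|\le Ce^{-cN},\qquad|c_N|\to\|\Phi_T\|^{-1}. \tag{22}$$

Choose $\delta<\delta_1$ with $4\kappa_*\delta<c$, where $c$ is the constant in (22). By (18), the error in (22) is negligible against the bounds of Proposition 8 for $\ell\le\delta N$. This proves the lower bound for $\ell\ge\ell_0$. For $\ell<\ell_0$ it follows from (B), because every even component of $\Phi_T$ is nonzero.

For the upper bound, sum the estimate for $\tilde P(k)$ over $\ell\le k\le n_1$, using
$$NI(k/N)\ge NI(\ell/N)+\kappa_*(k-\ell)/2,$$
and apply (22). ∎

## 6. Proof of Theorem 2

Test (1) on an eigenvector $u$ with $Tu=-\alpha u$. This gives $\langle u,hu\rangle=(\cosh\kappa_*-1)\langle u,Ku\rangle$. Hence $\kappa_0\le\kappa_*$, with equality on the torus by (2).

We have $\|e^{\kappa\mathcal N/2}\Phi_T\|^2=\det(1-e^{2\kappa}T^2)^{-1/2}$ for $\kappa<\kappa_*$, and the norm is infinite otherwise. So (B) and Fatou's lemma give divergence for $\kappa\ge\kappa_*$. The limit formula follows from (B) and uniform integrability, once boundedness is proved.

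Fix $0<\kappa=2s<\kappa_0$. Put
$$G=e^{-s}(1-Q)+Q,\qquad\Xi=\frac{G^{\otimes N}\Psi_N}{\|G^{\otimes N}\Psi_N\|}=\frac{e^{s\mathcal N}\Psi_N}{\|e^{s\mathcal N}\Psi_N\|}.$$
It suffices to prove
$$\langle\Xi,Q_1\Xi\rangle\to0. \tag{23}$$
Indeed, for any $\delta'>0$ and large $N$, Markov's inequality then gives
$$\langle\Psi_N,e^{\kappa\mathcal N}\Psi_N\rangle\le2\sum_{\ell\le\delta'N}e^{\kappa\ell}P_N(\ell).$$
For small $\delta'$ this is bounded, by Theorem 1 and (4). To prove (23) we may pass to subsequences.

### 6.1 A one-body inequality

Let $\mathcal V(\nu)=\iint\nu(x)v(x-y)\nu(y)$, with $v=g\delta$ in (GP). For a unit vector $u$, put $\nu_u=\overline{Gu}\;G^{-1}u$, so that $\int\nu_u=1$. Up to a phase, $u=u_0\varphi+z$ with $0\le u_0\le1$ and $z\in\mathfrak h$. Then
$$\operatorname{Im}\nu_u=-2u_0\sinh(s)\,\varphi\operatorname{Im}z.$$
For systems of positive type, $\operatorname{Re}\mathcal V(\nu)\ge-\mathcal V(\operatorname{Im}\nu)$. Since $2\sinh^2s=\cosh\kappa-1$ and $\kappa<\kappa_0$,
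$$e(u):=\langle u,hu\rangle+\tfrac12\operatorname{Re}\mathcal V(\nu_u-\varphi^2)\ge\langle z,(h-(\cosh\kappa-1)K)z\rangle\ge c\|Qu\|^2. \tag{24}$$

Put $\Xi^\pm=(G_1G_2)^{\pm1}\Xi$. The eigenvalue equation gives
$$\frac{E_N}N=\langle\Xi,h_1\Xi\rangle+\frac{N-1}{2N}\operatorname{Re}\langle\Xi^+,w_N\Xi^-\rangle. \tag{25}$$

### 6.2 The mean-field regime

Here $E_N\le0$. Since $W^2\le C(1+h_1)$, (25) gives $\langle\Xi,h_1\Xi\rangle\le C$. Let $\mu$ be the measure from (dF).

Cutting off to the finite-dimensional space $h_1+h_2\le R$ changes the interaction term by $O(R^{-1/2})$, so that term converges. The kinetic term is lower semicontinuous. Hence $\int e(u)\,d\mu\le0$, and (24) proves (23).

### 6.3 The Gross–Pitaevskii regime

Let $\xi=\gamma_N\Xi^-$. The operators $\gamma_N(1-Q_i)$, $i=1,2$, are uniformly bounded, so $\|\gamma_N(\Xi^+-\Xi^-)\|\le C$. Then (25) gives
$$\|\nabla_1\Xi\|+\|\gamma_N\Xi^\pm\|\le C.$$
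We may assume that the law of $\mathbb K/N$ in $\Xi$ converges. Let $L$ be large and not an atom of the limit. For $\Lambda>2\sqrt L$ and $R\ge1$, define
$$\chi=1(\mathbb K-2k^2\le LN),\qquad\Pi=\chi\,1(k^2>\Lambda^2N),\qquad\Pi_R=1(|p_1|,|p_2|\le R).$$
The cutoff $\chi$ depends only on $P,p_3,\dots,p_N$, so it commutes with $\gamma_N$. Below, $o(1)$ refers to the limits $N\to\infty$, $R\to\infty$, $\Lambda\to\infty$, in that order, at fixed $L$.

**Step 1: the equation at high relative momentum.** We claim that
$$\big\|\Pi\big(2k^2\Xi+N^{-1}\gamma_N^*\xi\big)\big\|\le C_L. \tag{26}$$
The eigenvalue equation reads
$$(\mathbb K-E_N)\Xi+N^{-1}\sum_{i<j}Y^{ij}=0,\qquad Y=G_1G_2\gamma_N^*\xi.$$
On the range of $\Pi$, particles $1$ and $2$ are exactly those with $p^2>LN$. Thus $\Pi Y=\Pi\gamma_N^*\xi$. Also, the corresponding projections $\Pi^{ij}$ are mutually orthogonal, so $\|\Pi\Xi\|\le C/N$. Hence $\|(\mathbb K-2k^2-E_N)\Pi\Xi\|\le C_L$.

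It remains to bound the other pairs. We have $|\hat Y|\le Cb(P;p_3,\dots,p_N)$, where $b=\|\hat\xi\|_{L^2(Vdy)}$. The function $b$ is symmetric in its last $N-2$ variables, and $\|b\|\le C$. Restrict $b$ to the set where exactly one prescribed variable among these has $p^2>LN$. By symmetry, the restriction has norm $O(N^{-1/2})$. With exactly two prescribed variables, the norm is $O(N^{-1})$.

Let $\psi=\Pi\psi$ be normalized and symmetric in the last $N-2$ variables. Then $\|\langle p_3\rangle\langle p_4\rangle\psi\|\le C_L$. Cauchy–Schwarz and (10) give
$$|\langle\psi,Y^{13}\rangle|\le C\|\langle p_3\rangle\psi\|\Big(\sum_{p^2\le LN}\langle p\rangle^{-2}\Big)^{1/2}N^{-1/2}\le C_LN^{-1/4},$$
$$|\langle\psi,Y^{34}\rangle|\le C\|\langle p_3\rangle\langle p_4\rangle\psi\|\,N^{-1}\le C_LN^{-1}.$$
There are $O(N)$ terms of the first kind and $O(N^2)$ of the second. With the prefactor $N^{-1}$, this proves (26).

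**Step 2: the scattering length.** Put
$$\zeta=\chi\xi,\qquad\Xi_{\rm hi}=\sqrt{2N}\,|k|\,\Pi\Xi,\qquad Z=(2N)^{-1/2}|k|^{-1}\Pi\gamma_N^*.$$
For $\mu=\Lambda\sqrt N$ we have $\sum_k|k^{-2}1(|k|>\mu)-(k^2+\mu^2)^{-1}|\le C\mu$. So (11) gives $Z^*Z=\chi\mathcal M^\circ+O(\Lambda N^{-1/2})$ in operator norm. By (26), $\Xi_{\rm hi}=-Z\zeta+O(C_L/\Lambda)$. Therefore
$$\gamma_N\Pi\Xi=Z^*\Xi_{\rm hi}=-\mathcal M^\circ\zeta+o(1),\qquad\|\Xi_{\rm hi}\|^2=\langle\zeta,\mathcal M^\circ\zeta\rangle+o(1).$$

On the range of $\chi-\Pi$ we have $\mathbb K\le3\Lambda^2N$. By symmetry of $\Xi$, this gives $\|\langle p_1\rangle\langle p_2\rangle(\chi-\Pi)\Xi^\pm\|\le C\Lambda^2$. Now use the improved form of (10) outside $\Pi_R$, together with $\Pi\Xi^\pm=\Pi\Xi$. We obtain
$$\chi\gamma_N\Xi^\pm=1\otimes\phi^\pm-\mathcal M^\circ\zeta+o(1),\qquad\phi^\pm=\operatorname{tr}\Pi_R\chi\Xi^\pm.$$
In particular, $\|\phi^\pm\|\le C+o(1)$. The equation with the minus sign gives $\zeta=f\otimes\phi^-+o(1)$. The equation with the plus sign then gives
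$$\langle\chi\gamma_N\Xi^+,\xi\rangle+\|\Xi_{\rm hi}\|^2=g\langle\phi^+,\phi^-\rangle+o(1). \tag{27}$$

**Step 3: the limit.** Orthogonality of the $\Pi^{ij}$ gives, for large $N$,
$$\|\nabla_1\Xi\|^2\ge\|1(|p_1|\le R)\nabla_1\Xi\|^2+\frac{N-1}{2N}\|\Xi_{\rm hi}\|^2.$$
Writing $\gamma_N\Xi^+=\xi+\gamma_N(\Xi^+-\Xi^-)$, we also have
$$\operatorname{Re}\langle(1-\chi)\gamma_N\Xi^+,\xi\rangle\ge-C\|(1-\chi)\Xi\|\ge-CL^{-1/2}.$$
Insert these bounds and (27) in (25), and use $E_N/N\to g/2$. The result is
$$\frac g2\ge\|1(|p_1|\le R)\nabla_1\Xi\|^2+\frac g2\operatorname{Re}\langle\phi^+,\phi^-\rangle-CL^{-1/2}-o(1). \tag{28}$$

Apply (dF) to $\Xi_L=1(\mathbb K\le LN)\Xi$. The resulting measure $\mu_L$ has mass $1-O(1/L)$, and $\int\|u\|_{H^1}^4d\mu_L<\infty$. Since $L$ is not an atom, $\Pi_R(\chi\Xi-\Xi_L)\to0$.

For fixed $R$, the term $\langle\phi^+,\phi^-\rangle$ is thus asymptotically the expectation in $\Xi_L$ of a finite-rank two-body operator. Letting $N\to\infty$ and then $R\to\infty$, it tends to $\iint\nu_u^2\,dx\,d\mu_L$. The kinetic term in (28) only decreases when $\Xi$ is replaced by $\Xi_L$. Since $\int\nu_u^2=1+\int(\nu_u-1)^2$, (28) becomes
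$$\int e(u)\,d\mu_L(u)\le CL^{-1/2}.$$
By (24) and $\|\Xi-\Xi_L\|\le CL^{-1/2}$, we get $\limsup\langle\Xi,Q_1\Xi\rangle\le CL^{-1/2}$. Letting $L\to\infty$ proves (23), and with it Theorem 2. ∎

## References

[BBCS] C. Boccato, C. Brennecke, S. Cenatiempo, B. Schlein, *Bogoliubov theory in the Gross–Pitaevskii limit*, Acta Math. 222 (2019), 219–335.

[BBR] N. Behrmann, C. Brennecke, S. Rademacher, *Exponential control of excitations for trapped BEC in the Gross–Pitaevskii regime*, arXiv:2501.15803.

[CRT] F. Coudreuse, S. Rademacher, O. Tse, *Probabilistic representation and limit theorems for particle numbers of quasi-free states*, arXiv:2609.10840.

[LNR] M. Lewin, P. T. Nam, N. Rougerie, *Derivation of Hartree's theory for generic mean-field Bose systems*, Adv. Math. 254 (2014), 570–621.

[LNSS] M. Lewin, P. T. Nam, S. Serfaty, J. P. Solovej, *Bogoliubov spectrum of interacting Bose gases*, Comm. Pure Appl. Math. 68 (2015), 413–471.

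[MP] D. Mitrouskas, P. Pickl, *Exponential decay of the number of excitations in the weakly interacting Bose gas*, arXiv:2307.11062.

[NR] P. T. Nam, S. Rademacher, *Exponential bounds of the condensation for dilute Bose gases*, arXiv:2307.10622.

[R] S. Rademacher, *Generating function for quantum depletion of Bose–Einstein condensates*, arXiv:2410.13576.

[RS] S. Rademacher, B. Schlein, *Central limit theorem for Bose–Einstein condensates*, arXiv:1903.00365.

[vdDM] L. van den Dries, C. Miller, *Geometric categories and o-minimal structures*, Duke Math. J. 84 (1996), 497–540.
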